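\documentclass[11pt]{amsart}
\usepackage{lmodern,amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb C}\newcommand{\BQ}{\mathbb Q}\newcommand{\BZ}{\mathbb Z}
\newcommand{\BP}{\mathbb P}\newcommand{\BE}{\mathbb E}\newcommand{\BD}{\mathbb D}
\newcommand{\CA}{\mathcal A}\newcommand{\CO}{\mathcal O}\newcommand{\CK}{\mathcal K}
\newcommand{\CW}{\mathcal W}\newcommand{\CQ}{\mathcal Q}
\newcommand{\sH}{\mathsf H}\newcommand{\st}{\mathsf t}\newcommand{\sV}{\mathsf V}
\newcommand{\sX}{\mathsf X}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\ch}{ch}
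\DeclareMathOperator{\td}{td}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\CT}{CT}\DeclareMathOperator{\Ind}{Ind}

\begin{document}
\title[The splitting principle for $K3^{[n]}$-type]{On the splitting principle for hyper-K\"ahler varieties of $K3^{[n]}$-type via extension correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every projective hyper-K\"ahler variety of $K3^{[n]}$-type has a multiplicative Chow--K\"unneth decomposition, as predicted by Beauville and Shen--Vial. Moreover its Chow motive, together with the cup-product, is determined by the degree~$2$ motive and the Beauville--Bogomolov--Fujiki form. For these varieties we deduce (a) the weak splitting conjecture, (b) the Beauville--Voisin conjecture for cycles of dimension at most $551$, and (c) a reduction of the multiplicative Orlov conjecture for Chow motives to Bloch's conjecture on correspondences of surfaces.
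\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Varieties are complex, and all Chow groups and motives have $\BQ$-coefficients.

\subsection{The splitting principle and the Orlov conjecture}
The small diagonal makes the Chow motive $h(X)$ of a nonsingular projective variety into an algebra. For an abelian variety this algebra is graded. Beauville \cite{B} predicted a similar splitting for hyper-K\"ahler varieties, and Shen--Vial gave the prediction the following form.

\begin{conj}[Splitting principle \cite{B,SV}]\label{conjMCK}
A projective hyper-K\"ahler variety $X$ has a Chow--K\"unneth decomposition $h(X)=\bigoplus_i h_i(X)$ which is multiplicative, \emph{i.e.},
\[
\cup: h_i(X)\otimes h_j(X)\to h_{i+j}(X).
\]
\end{conj}

The same algebra is expected to be a derived invariant.

\begin{conj}[Multiplicative Orlov conjecture \cite{FV}]\label{conjFV}
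If $X,X'$ are hyper-K\"ahler varieties with $D^b(X)\simeq D^b(X')$, then $(h(X),\cup)\simeq(h(X'),\cup)$.
\end{conj}

Conjecture \ref{conjMCK} was proven for $K3$ surfaces \cite{BV}, their Hilbert schemes \cite{Vial,NOY}, generalized Kummer varieties \cite{FTV}, and Fano varieties of lines on cubic fourfolds \cite{SV,FLV}. Each of these proofs uses an explicit model of the variety, which a general polarized deformation does not have. Maulik--Shen--Yin \cite{MSY} proved the homological version of Conjecture \ref{conjFV} for $K3^{[n]}$-type, and Abuaf \cite{Abuaf} extended it to all hyper-K\"ahler varieties. For Chow motives, \cite{MSY} derives Conjecture \ref{conjMCK} for $K3^{[n]}$-type from a conjectural Fourier theory. It also treats moduli of sheaves on $K3$ surfaces of Picard rank $1$, assuming Franchetta properties.

\subsection{Hyper-K\"ahler varieties of $K3^{[n]}$-type}
The main result settles Conjecture \ref{conjMCK} for this deformation type, in every dimension and for every polarization.

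\begin{thm}\label{thmA}
Every projective hyper-K\"ahler variety $X$ of $K3^{[n]}$-type has a multiplicative Chow--K\"unneth decomposition
\[
h(X)=\bigoplus_{k=0}^{2n}h_{2k}(X),\qquad c_k(X)\in\CH^k(h_{2k}(X)).
\]
\end{thm}

The proof also computes the algebra. The motive $h_2(X)$ is a direct summand of the motive of a surface, and $\sV_X:=h_2(X)(1)$ carries a perfect symmetric pairing which lifts the Beauville--Bogomolov--Fujiki form.

\begin{thm}\label{thmB}
Let $X,X'$ be projective of $K3^{[n]}$-type. Any isometry of Chow motives $\sV_X\simeq\sV_{X'}$ extends to an isomorphism $(h(X),\cup)\simeq(h(X'),\cup)$ which preserves the gradings, the Chern classes, and the degree maps.
\end{thm}

An explicit presentation is given in Theorem \ref{thmC}. It has the following consequences for the conjectures of Beauville \cite{B}, Voisin \cite{Voisin}, and O'Grady \cite{OG}.

\begin{cor}\label{corA}
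Let $X$ be projective of $K3^{[n]}$-type.
\begin{enumerate}
\item[(a)] The subring of $\CH^*(X)$ generated by divisors injects into cohomology.
\item[(b)] The subring generated by divisors and Chern classes injects into cohomology in dimensions at most $551$. In particular it contains a unique $0$-cycle $o_X$ of degree $1$, and the full Beauville--Voisin conjecture holds for $n\leq276$.
\item[(c)] The modified diagonals $\Gamma^m(X,o_X)$ vanish for $m\geq2n+1$.
\end{enumerate}
\end{cor}

We do not prove Conjecture \ref{conjFV} unconditionally. However, Theorem \ref{thmB} turns it into a question about $0$-cycles on surfaces.

\begin{cor}\label{corB}
Let $X,X'$ be derived equivalent varieties of $K3^{[n]}$-type. Assume that the homologically trivial endomorphisms of $\sV_X$ and $\sV_{X'}$ are nilpotent; this follows from Bloch's conjecture on correspondences of surfaces. Then $(h(X),\cup)\simeq(h(X'),\cup)$.
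\end{cor}

\subsection{Idea of the proof}
By specialization we may assume that $X$ is very general. It is then a moduli space of objects on a noncommutative $K3$ surface, whose algebraic Mukai lattice $N$ is positive definite of rank $2$. The Chern characters $x_k$ of the universal object generate $h(X)$. An integral $\int_Xx_{k_1}\cdots x_{k_m}$ is an algebraic cycle, and we call $\sum k_i-2n$ its \emph{defect}. Theorem \ref{thmA} amounts to the vanishing of all integrals of nonzero defect.

Sections \ref{sec1} and \ref{sec2} treat defects $\leq0$. An isomorphism of Fourier--Mukai kernels gives a linear equation for the integrals, and in this range its only solution is a Gaussian expectation.

For positive defects we use the other vectors of $N$. If $u,v\in N$ are orthogonal, then extensions of objects of classes $u,v$ define a correspondence which commutes with the transcendental part of $x_1$ (Section \ref{sec3}). By $\mathfrak{sl}_2$-theory, the first nonzero integrals of positive defect produce an operator commuting with this correspondence. We classify such operators in Section \ref{sec4}. In Section \ref{sec5} we deduce that, for long vectors $u,v$, the operator can be removed by a change of generators. A second extension correspondence carries the result back to $X$.

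\subsection{Relations to other work}
\begin{enumerate}
\item[(a)] The formula for the diagonal is due to Markman \cite{Mark1}; its use in the Chow ring goes back to \cite{MZ}. Viewing a general $X$ as a moduli space on a noncommutative $K3$ surface is the idea of Markman--Mehrotra \cite{MM}. For Hilbert schemes, Maulik--Negu\c t \cite{MN} proved Corollary \ref{corA}(a).
\item[(b)] The proof of Proposition \ref{kernel} is inspired by $\BP$-functors \cite{Add} and by the nil-Hecke relation of \cite{CR}. The Gaussian field is the one in Kerov's central limit theorem \cite{IO}, and we characterize it in the manner of Stein's equation.
\item[(c)] The formula for extensions is a vertex operator, as in Joyce's theory \cite{GJT}. The splitting in Section \ref{sec5} is a first order form of Deligne's \cite{Del}. The codimension estimate in Section \ref{sec3} is Mumford's argument; \emph{cf.} \cite{SYZ}.
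\end{enumerate}

\section{Moduli spaces and an identity of kernels}\label{sec1}

The case $n=1$ is \cite{BV}, so we assume $n\geq2$.

\subsection{Conventions}
For Chow motives we set $\Hom^j(A,B)=\Hom(A,B(j))$, so that $\Hom^j(\one,h(X))=\CH^j(X)$. We work in the rigid tensor category with morphisms $\Hom^*$. The Adams operation $\psi^k$ multiplies $\Hom^j$ by $k^j$, and $(-)^\vee=\psi^{-1}$. Note that
\begin{equation}\label{scalars}
\Hom^j(\one,\one)=0,\qquad j\neq0.
\end{equation}
We write formulas with elements, as for vector spaces. A free variable stands for a tensor factor, and operators may depend linearly on such variables.

\subsection{Moduli spaces}
Let $(X,h)$ be a polarized variety of $K3^{[n]}$-type. Then $H^2(X,\BZ)=v_0^\perp$ for a primitive vector $v_0$ of the Mukai lattice. Let $N$ be the saturation of $\BZ v_0+\BZ h$. The triple $(N,v_0,h)$ determines the deformation type of $(X,h)$; see \cite[Sections 7 and 9]{Mark2}. For $w\in N$ we put $n_w=w^2/2+1$.

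\begin{prop}\label{family}
Let $\CW\ni v_0$ be a finite set of primitive vectors spanning $N_\BQ$, and let $C\gg0$. There are a $K3$ surface $S$, a primitive embedding of $N$ in its algebraic Mukai lattice, and a stability condition, with the following properties.
\begin{enumerate}
\item[(a)] The central charge $Z$ restricts to an isometry $N_{\mathbb R}\simeq\BC$. Stable objects with $|Z|\leq C$ have Mukai vector in $N$. For $w\in\CW$, the moduli space $M_w$ is projective of $K3^{[n_w]}$-type.
\item[(b)] There is a formal noncommutative deformation of $S$ over $\BC[[t_1,\dots,t_{20}]]$ along which all the $M_w$ and their twisted universal objects lift. The lifts are projective. That of $M_{v_0}$ is a universal polarized deformation, of the same type as $(X,h)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a basis $v_1,v_2$ of $N$ with $v_1^2\gg0$, and a $K3$ surface with $\mathrm{Pic}(S)=\BZ H$ and $H^2=v_1^2$. Embed $N$ by $v_1\mapsto(0,H,-(v_1,v_2))$ and $v_2\mapsto(1,0,-v_2^2/2)$. The complement of $N$ in the algebraic Mukai lattice is spanned by a vector of very negative square. So a class outside $N$ with bounded projection to $N_{\mathbb R}$ has square less than $-2$. By \cite{Br} the positive plane $N_{\mathbb R}$ is the central charge of a stability condition. Now (a) follows from \cite{BM}, which also shows that $w^\perp\cap N$ contains an ample class.

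Deformations of $\CO_S$ as an algebroid are governed by Hochschild cohomology \cite{LV}. They are unobstructed since $HH^3(S)=0$, and they remain Calabi--Yau since $HH^1(S)=0$. In this $22$-dimensional base, the locus where $N$ stays of Hodge type is nonsingular of dimension $20$. Simple objects with Mukai vector in $N$ are unobstructed along it, by the semiregularity theorem \cite{Pr}; see also \cite{Perry}.

Over a small extension, the universal object therefore lifts locally on $M_w$. The lifts form a torsor under $\mathcal{E}xt^1=T_{M_w}$. Hence the local lifts of the pair (space, object) are unique up to scalars, and they glue to a lift with a gerbe. Determinants of complexes $\RHom(F,-)$ lift the ample class. Finally, Mukai's isomorphism $v_0^\perp\simeq H^2(M_{v_0})$ identifies the tangent space of the base with the primitive part of $H^{1,1}(M_{v_0})$.
\end{proof}

The complexes $\RHom$ between universal objects, and finite diagrams formed by them, are algebraic by Grothendieck's existence theorem. Unless we refer to the closed fiber, $M_w$ now denotes the geometric generic fiber, regarded as a complex variety. Until Section \ref{final} we take $X=M_{v_0}$; it has Picard rank $1$. The set $\CW$ will be chosen in Section \ref{descent}.

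Put $Y=\coprod_{w\in\CW}M_w$ and
\[
\kappa=-\ch\RHom(F,E)\in\CH^*(Y\times Y).
\]
We twist the universal objects by $\BQ$-line bundles so that $c_1(\kappa)=0$ on each $M_w\times M_w$. Serre duality gives ${}^t\kappa=\kappa^\vee$. By \cite{Mark1,MZ} we have
\begin{equation}\label{diag}
[\Delta_X]=c_{2n}(\kappa)\in\CH^{2n}(X\times X),\qquad \ch(T_X)=2+\Delta^*\kappa.
\end{equation}

\subsection{An identity of kernels}
Let $M$ be the closed fiber of $M_w$, and write $n=n_w$. Let $E$ be the universal object, and set $L=\det\RHom(E_o,E)$ for a point $o\in M$. Consider the functors
\[
\Phi_k(G)=R\Gamma(M,G\otimes E^{\boxtimes k})\in D^b_{\mathfrak S_k}(S^k),
\]
and put $\BD=\Phi_{2n-2}(L)$. The formulas
\[
P(a)=\Phi_{2n-1}\big(L\otimes\RHom(E,a)\big),\qquad I(a)=\Ind_{\mathfrak S_{2n-2}}^{\mathfrak S_{2n-1}}(\BD\boxtimes a),\qquad a\in D^b(S),
\]
define two equivariant kernels on $S\times S^{2n-1}$.

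\begin{prop}\label{kernel}
We have $I\simeq P\oplus P[2]$, and $\Ext^i(P,P)=0$ for $i<0$ and $i=1$.
\end{prop}

\begin{proof}
The right adjoint of $\Phi_k$ is $R(-)_y=\RHom(E_y^{\boxtimes k},-)^{\mathfrak S_k}[2n]$. The kernel of $R\Phi_k$ is $(\Sym^k\CK)[2n]$, where $\CK=\RHom(E_y,E_x)$.

\emph{Step 1.} Away from the diagonal, $\CK$ is a bundle of rank $2n-2$ in degree $1$. Near the diagonal it is a complex $\CO\to\CO^{2n}\to\CO$. The first map is given by equations of the diagonal. The second is obtained from the first by a skew form, which is nondegenerate by Serre duality. The complex $R\Gamma(\Sigma,\mathcal L)$ has the same local form, where $\Sigma$ is a curve of genus $n$ and $\mathcal L$ is a varying rank $1$ local system.

Choose $\omega\in HH^2(S)$ with nonzero image in $\Ext^2(E_x,E_x)$. Summed over the factors, it acts on $\Sym^k\CK$. On $\Sym^kR\Gamma(\Sigma,\mathcal L)=R\Gamma(\Sigma^{(k)},\mathcal L)$ this action is, up to a unit, the class of $\Sigma^{(k-1)}$. The Abel--Jacobi map is a $\BP^{n-1}$-bundle for $k=2n-1$. For $k=2n-2$ its fibers are $\BP^{n-2}$, except for one $\BP^{n-1}$. We read off (i) and (ii) below, while (iii) is the acyclicity lemma.
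\begin{enumerate}
\item[(i)] $R\Phi_{2n-1}=\bigoplus_{i=0}^{n-1}\omega^i\cdot\mathrm{id}[-2i]$.
\item[(ii)] The cohomology sheaves of $(\Sym^{2n-2}\CK)[2n]$ are $L_y\otimes L_x^{-1}$ in degree $-2$, and $\CO_\Delta$ in degrees $0,2,\dots,2n-4$. Powers of $\omega$ map the first onto the others.
\item[(iii)] $\CK^{\otimes(2n-2)}[2n]$ has no cohomology in degrees less than $-2$.
\end{enumerate}
As an object on $M\times S$, the family $E$ is simple and has no negative self-extensions. It is rigid since $H^1(\CO_M)=H^0(T_M)=0$. By (i), the same holds for $P$.

\emph{Step 2.} By (ii), $\Ext^*(\BD,\BD)$ begins in degree $-2$ with a single class $\tau$. Its degree $0$ part is spanned by $\omega\tau$, $\bar\sigma\tau$, $\tau\bar\sigma$, where $\bar\sigma\in H^2(\CO_M)$ acts through $L$. Thus $\mathrm{id}_\BD$ lies in the two-sided ideal generated by $\tau$. Mackey's formula gives
\[
\Ext^*(I,I)=\Ext^*(\BD,\BD)\otimes HH^*(S)\ \oplus\ \Ext^{*-2}_{\mathfrak S_{2n-3}}(\BD,\BD).
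\]
By (iii), $\Ext^{-2}(I,I)$ is spanned by $\Ind(\tau)$.

\emph{Step 3.} We have $RI(a)=R\BD\otimes\RHom(E,a)$. By (ii), the fibers of $R\BD$ have the graded dimension of $H^*(\BP^1\times\BP^{n-1})[2]$, and the lowest cohomology sheaf is $L$. By adjunction we obtain $b:P[2]\to I$. Take $a=E_{y'}$ and a point $y\neq y'$, so that $\RHom(E_y,a)$ lies in a single degree. Then $R(b)$ is injective on the fiber at $y$, by (i), (ii), and $\omega$-linearity.

Apply this construction to $E^\vee$ and dualize. We obtain $b':I\to P$ such that $R(b')$ is surjective on the same fiber. Hence $bb'\neq0$, and $\Ind(\tau)$ factors through $P$. By Step 2 and the Krull--Schmidt property, $I$ is a sum of shifts of $P$. The fibers of $RI$ and $RP$ determine the shifts.
\end{proof}

A \emph{test class} is a morphism $b\in\Hom^*(h(Y),T)$ to some motive $T$. We set
\[
x(b)=(b\otimes1)\kappa,\qquad p_k(b)=\psi^kx(b),\qquad\langle b,b'\rangle=(b\otimes b'^\vee)\kappa.
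\]
Evaluation at two points of $Y$ with independent Mukai vectors embeds $N_\BQ$ isometrically in the space of test classes.

\begin{cor}
For $k_i\geq1$ with $\sum k_i=2n_w-1$, we have
\begin{equation}\label{stein}
\int_{M_w}p_{-1}(b)\prod_ip_{k_i}(b_i)\,\td=-\frac12\sum_{i:\,k_i=1}\langle b_i,b\rangle\int_{M_w}\prod_{l\neq i}p_{k_l}(b_l)\,\td .
\end{equation}
\end{cor}

\begin{proof}
Both kernels are defined on the formal deformation. As $\Ext^1(P[2],I)=0$, the inclusion $P[2]\to I$ lifts to every order. Its cone is $P$ by rigidity. Pairing with universal objects gives an equivariant triangle on $Y^{2n}$, which is algebraic. So $[I]=2[P]$ holds in equivariant $K$-theory on the generic fiber. Restrict to a partial diagonal and take the trace of a permutation of cycle type $(k_i)$. A $k$-cycle has trace $\psi^k$ on a $k$-th tensor power, and only the fixed points of the permutation contribute to the induced object. We conclude by Grothendieck--Riemann--Roch.
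\end{proof}

\section{Integrals of non-positive defect}\label{sec2}

\subsection{The Gaussian functional}
Let $\sH$ be a motive with a perfect symmetric pairing, and let $w\in\sH$ satisfy $w^2=2n-2>0$. Consider polynomials in a series $x=w+x_1+x_2+\cdots$, where $x_k\in\sH$ has degree $k$. Let $\CA_w=\bigoplus_d\CA_w^d$ be the algebra of polynomials which are invariant under twisting $x\mapsto xe^s$. It is the polynomial algebra on the slice $(x_1,w)=0$.

Let $G_1,G_2,\ldots$ be independent centered Gaussian variables in $\sH$, with
\[
\BE\,(G_k,\eta)(G_k,\eta')=-k(\eta,\eta');
\]
expectations are defined by Wick's rule. For $F=F_0+\sum_{k\geq1}F_k(\zeta^k+\zeta^{-k})$ put $\tr F=F_0w+\sum F_kG_k$. For $f\in\CA_w$ we define $\BE f$ by substituting $x_k=\tr(\zeta+\zeta^{-1})^k/k!$.

\begin{thm}\label{nonpos}
There are a motive $\sH=N_\BQ\oplus\st$ of rank $24$ with a perfect symmetric pairing, and classes $x_k\in\Hom^k(\one,\sH\otimes h(M_w))$ with $x_0=w$, for $w\in\CW$, such that the following hold.
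\begin{enumerate}
\item[(a)] We have $\kappa=(y^\vee,x)$, where $y,x$ are the classes on the two factors.
\item[(b)] The motive $\st(-1)$ is a summand of $h(X)$ and of the motive of a surface. Its projector kills $\CH^0(X)$ and $\CH^1(X)$.
\item[(c)] For $f\in\CA_w^d$, the integral $\rho_w(f)=\int_{M_w}f(x)$ vanishes if $d<2n_w$, and equals $(-1)^{n_w}\BE f$ if $d=2n_w$.
\end{enumerate}
\end{thm}

The restriction of $\rho_w$ to $\CA^d_w$ is a morphism of degree $d-2n_w$, the \emph{defect}. A \emph{gauge transformation} is an automorphism $g=1+(\text{positive degree})$ of $\sH$ with $(g^\vee\eta,g\eta')=(\eta,\eta')$. Theorem \ref{nonpos} remains true after replacing $x$ by $gx$.

\subsection{Proof of Theorem \ref{nonpos}}
Fix $w$ and write $n=n_w$. We view \eqref{stein} as an equation for a functional $Z$ on polynomials of weight $2n-2$ in the $p_k=\sum_lk^lx_l$, where $p_k$ has weight $k$. We call $Z$ \emph{small} if it kills everything of order greater than $2n$ in the $x_l$. For $j\leq0$, the component of $\int(-)\td$ in $\Hom^j$ is small.

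\emph{Step 1: a solution.} Put $\mu=\epsilon^{-1}(1+\epsilon\zeta)(1+\epsilon\zeta^{-1})$ and $\delta=\epsilon^{-1}-\epsilon$. Substitute $p_k=\tr\mu^k$, and define
\[
Z^G(f)=(-1)^n\CT_\epsilon(\delta^2\,\BE f),
\]
where $\CT$ is the constant term. Since $\log(\epsilon\mu)=\epsilon(\zeta+\zeta^{-1})+O(\epsilon^2)$, this functional is small, and it equals $(-1)^n\BE$ in order $2n$. We have
\[
\mu^{-1}=\delta^{-1}\Big(1+\sum_k(-\epsilon)^k(\zeta^k+\zeta^{-k})\Big).
\]
Expectations of polynomials in $p_1,p_2,\ldots$ are invariant under $\epsilon\mapsto\epsilon^{-1}$, whereas $\delta$ changes sign. So the mean of $p_{-1}$ does not contribute to the left side of \eqref{stein}. The contraction of $p_{-1}$ with $\tr F(\mu)$, for a polynomial $F$, contributes $-\delta\sum k(-\epsilon)^kF_k$. Its invariant part is
\[
-\tfrac12\delta\cdot\zeta\partial_\zeta F|_{\zeta=-\epsilon}=-\tfrac12\delta^2F'(0).
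\]
Hence $Z^G$ satisfies \eqref{stein}.

\emph{Step 2: uniqueness.} Put $\hat w=w/w^2$ and
\[
P_k=p_k/p_1(\hat w)^k,\qquad\nu_l=\sum_k(-1)^{l-k}\tbinom lkP_k=l!\,x_l+\text{higher order}.
\]
Give $\nu_l$ degree $l$, and note that $\nu_1(\hat w)=0$ and $P_{-1}=\sum(-1)^l\nu_l$. For $Z'(f)=Z(f\,p_1(\hat w)^{2n-2})$, the equation in the direction $\eta$ reads
\[
Z'(P_{-1}(\eta)g)=-\tfrac12Z'(\partial_\eta g),\qquad\deg g\leq2n-1.
\]
Here $\deg\partial_\eta g\leq2n-2$. For $\eta\perp w$, the operator $\partial_\eta$ is the derivative in $P_1$, so $\partial_\eta\nu_l(\eta')=(-1)^{l-1}l(\eta',\eta)$. The operator $\partial_{\hat w}$ preserves the number of factors in each direction orthogonal to $w$.

Fix an anisotropic $a\perp w$. Prescribe the number of factors in each direction other than $a,w$. For a small solution we claim:
\begin{enumerate}
\item[$(*)$] If $Z'$ kills the monomials with $m+2$ factors in the direction $a$, then it kills those of degree less than $2n$ with $m$ such factors.
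\end{enumerate}
Indeed $\partial_a$ maps onto the polynomials of degree at most $2n-2$, which settles these degrees. For $\deg g=2n-1$, the equation for $\hat w$ then reads $Z'(g)=0$.

Suppose now that there is a further direction $b$ whose equation has zero right side. Take $m$ maximal. For $\deg g=2n-l$, statement $(*)$ turns this equation into $Z'(\nu_l(b)g)=0$. Therefore
\begin{enumerate}
\item[$(**)$] a small solution with such a factor $b$ is zero.
\end{enumerate}

\emph{Step 3: directions in $N$.} By \eqref{scalars} these integrals are numbers. We compute them in the cohomology of the closed fiber, where we may use orthonormal directions $a\in N_\BC$ and $b\perp N$, both orthogonal to $w$. Let $Z'$ be the difference of the two solutions. Suppose that it is nonzero on a monomial in the directions $w,a$, and take the number $m$ of $a$-factors maximal.

Let $g$ be such a monomial with $m'\equiv m \pmod 2$ factors $a$, of degree $2n-k-l$. By descending induction on $m'\geq m-2$, statement $(*)$ and the equation for $b$ give
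\[
Z'(\nu_l(b)\nu_k(b)g)=\tfrac12(-1)^{k+l}k\,Z'(g).
\]
(The induction continues because the right side is zero for $m'\geq m$.) The left side is symmetric in $k,l$. So $Z'(g)=0$ if $m'=m-2$ and $\deg g<2n-2$. The equations for $a$ and $\hat w$ now show that the only monomial with $m$ factors $a$ on which $Z'$ can be nonzero is $\nu_1(a)^{2n}$. There both solutions equal $(2n-1)!!$, by the Fujiki relation. Thus the integrals in the directions of $N$ agree with $Z^G$.

\emph{Step 4: the motive $\sH$.} Call a test class $b$ \emph{normalized} if $\langle b,N\rangle=0$ and $x(b)|_X$ has only components of positive degree. Let $b,b'$ be normalized, and consider the integrals over $X$ which are linear in both. By Step 3 and $(**)$, their component in $\Hom^j$, for $j\leq0$, is the Gaussian solution with pairing $\langle b,b'\rangle_j$. Evaluating on $\nu_1(b)\nu_1(b')\nu_1(h)^{2n-2}$ gives, for a constant $c\neq0$,
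\begin{equation}\label{twopoint}
\langle b,b'\rangle_j=0\quad(j<0),\qquad\langle b,b'\rangle_0=c\int_Xh^{2n-2}x_1(b)x_1(b').
\end{equation}

Make the identity of $h(Y)$ orthogonal to $N$. This replaces $\kappa$ by a class $\kappa'$ with zero rank and zero $c_1$. After one Tate twist we get a normalized test class with values in $h(Y)(1)$. Let $b_1$ be its projection to $h(X)(1)$, and put $\ell=\kappa'_2|_{X\times X}$. We have $\langle b,b_1\rangle=-x(b)|_X$ for every normalized $b$. So \eqref{twopoint} says that $x_1(b)|_X$ is fixed by the correspondence $-c\,\ell\circ h^{2n-2}$.

Taking $b=b_1$, we see that this correspondence is a projector. It defines a summand $\st$ of $h(X)(1)$, on which $\ell$ induces a perfect pairing. The projector factors through a complete intersection surface, and it realizes the primitive part of $H^2(X)$. This proves (b).

Let $b_0$ be the projection of $b_1$ to $\st$. The pairing $\langle b_0,b_0\rangle$ is its perfect degree $0$ part composed with a unipotent operator. After correcting $b_0$ by a square root of this operator, it has degree $0$.

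Let $b$ be orthogonal to $N$ and $b_0$. If $x(b)|_X\neq0$, twist $b$ so that the leading term has degree $1$. This term is fixed by the projector, and so it vanishes by \eqref{twopoint}. Hence $x(b)|_X=0$. All twists of $b$ are then normalized, and \eqref{twopoint} shows that $b$ is orthogonal to every test class. This proves (a), with $x$ given by $N$ and $b_0$.

Finally, (c) follows from Step 3 and $(**)$, by induction on the number of factors in $\st$. \qed

\section{Extension correspondences}\label{sec3}

Let $u,v\in\CW$ be independent with $r=(u,v)\geq0$. The sum $w=u+v$ need not be primitive. We write $x,y$ for the classes on $M_u,M_v$, and $c_i$ for the Chern classes associated with the Chern character $\pi=-(y^\vee,x)$. Let $\mathsf p$ be the $\CA_u\otimes\CA_v$-linear map with $\mathsf p(\xi^i)=c_{i+1-r}$. Put $z=xe^\xi+y$, and define
\begin{gather*}
\Theta:\CA_w\to\CA_u\otimes\CA_v,\qquad\Theta(\gamma)=\mathsf p(\gamma(z)),\\
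T(\gamma,\alpha)=\int_{M_u\times M_v}\Theta(\gamma)\,\alpha.
\end{gather*}
The map $\Theta$ has degree $1-r$. Exchanging $u$ and $v$ changes it only by a sign.

The \emph{width} of $(u,v)$ is the minimum of $(g,w-g)$, where $g$ runs over the points of $N$ in the parallelogram spanned by $u,v$, other than the vertices. For $g=su+tv$ we have $(g,w-g)\geq s(1-s)u^2+t(1-t)v^2$. If $r=0$, the width is therefore at least $\min(|u|,|v|)/2$. In general $t\neq0,1$, and the denominator of $t$ is at most $|u||v|$. So the width is also at least $|v|/(2|u|)$.

\begin{prop}\label{sym}
Fix $D,r,r'$. Let $w=u+v=u'+v'$ be two decompositions of large enough width, and let $C\geq|w|$. For $\alpha\in\CA_u\otimes\CA_v$ of degree $d\leq D$, there is an element $\nabla\alpha=\sum_{j\geq0}\nabla_j\alpha$, where $\nabla_j\alpha\in\CA_w^{d+r-1-j}$ has coefficients in $\Hom^j$. The same holds for $(u',v')$, and
\begin{equation}\label{symeq}
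T(\gamma\cdot\nabla'\alpha',\alpha)=T'(\gamma\cdot\nabla\alpha,\alpha')
\end{equation}
whenever $\gamma$ is the product of an element of $\CA_w^{\leq D}$ with an arbitrary polynomial in the $\st$-component $z_1^\st$. If $r=0$, there is $\alpha_0$ of degree $1$ with $\nabla\alpha_0=1$.
\end{prop}

\begin{proof}
Order the phases so that $\phi(u)<\phi(v)$ and $\phi(u')<\phi(v')$. Let $\BP\to M_u\times M_v$ parameterize lines in $\Ext^1(F,E)$, with universal extension $E(1)\to G\to F$. Since $\RHom(F,E)$ is a two-term complex, $\BP$ is a derived zero locus in a projective bundle. The push-forward of its virtual class is given by $\mathsf p$.

Let $\CQ\to\BP\times M_{u'}$ parameterize lines in $\Hom(E',G)$. Where $G$ is stable, this is again a derived zero locus. Call a point of the closed fiber of $\CQ$ \emph{good} if $G$ and the cone $F'$ of $E'\to G$ are both stable.

\emph{Step 1: the other points lie over a subset of $M_u\times M_v$ of large codimension.} Suppose that $G$ is not stable. Its stable factors have phases in $[\phi(u),\phi(v)]$. Their classes are not $\{u,v\}$, since the extension does not split.

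Suppose instead that $G$ is stable and $F'$ is not. Let $F'_+$ be the part of $F'$ of phase greater than $\phi(v')$, and let $G_1$ be the fiber of $G\to F'/F'_+$. Then $G_1$ is also an extension of $F'_+$ by $E'$. These two triangles show that $G_1$ has phases in $[\phi(u'),\phi(w)]$, and that $F'/F'_+$ has phases in $[\phi(w),\phi(v')]$. Both objects are nonzero, and $G_1$ does not have class $u'$.

In either case, Proposition \ref{family}(a) shows that $G$ is filtered by $k\geq2$ stable objects whose classes $g_i$ are lattice points of one of the two parallelograms, other than vertices. Hence
\[
n_w-\sum n_{g_i}=\tfrac12\sum(g_i,w-g_i)-(k-1)\geq\text{width}-1.
\]
Mukai's $2$-form is additive in exact triangles of families. So the symplectic form of $M_u\times M_v$ has rank at most $2\sum n_{g_i}$ on the locus in question. As $n_u+n_v=n_w-r+1$, this locus has codimension at least $\text{width}-r$.

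\emph{Step 2: symmetry.} A good point is the same as a point of $\BP\times\BP'$ with $G\simeq G'$ stable. Near it, the space of lines in $\Hom(G',G)$ is the closed subscheme of $\CQ\times_{M_{u'}}\BP'$ where $F'[-1]\to E'\to G$ vanishes. This subscheme is proper over $\CQ$. It maps isomorphically onto the formal neighborhood of each good point, and hence onto a Zariski neighborhood.

On the generic fiber we thus obtain a common open subscheme $\CQ^\circ$ of $\CQ$ and $\CQ'$. It contains the preimages of open subsets $O\subset M_u\times M_v$ and $O'\subset M_{u'}\times M_{v'}$ whose complements have large codimension. Acyclicity is an open condition, so we may assume that $z$ and $z'$ agree on $\CQ^\circ$ up to twist. Both virtual tangent complexes have class
\[
4-\RHom(G,G)+\RHom(E,F)+\RHom(E',F'),
\]
with the tautological twists. By Siebert's formula \cite{Si} the two virtual classes agree on $\CQ^\circ$. Represent this class by a cycle. Let $\Gamma$ be obtained by closing up and resolving its components, so that $\Gamma$ maps to $\BP$ and $\BP'$.

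\emph{Step 3: the identity.} The class $z_1^\st-z_1'^\st\in\CH^2(\Gamma\times X)$ is supported on a divisor of $\Gamma$. It comes from divisor classes on products $W\times X$, so it is killed by the projector in Theorem \ref{nonpos}(b). Thus $z_1^\st=z_1'^\st$ on all of $\Gamma$. This class is pulled back from $M_u\times M_v$, and also from $M_{u'}\times M_{v'}$.

We compute $\int_\Gamma\gamma\alpha\alpha'$ by pushing forward to $M_u\times M_v$. The polynomial in $z_1^\st$ comes out by the projection formula. What remains is a class on $M_u\times M_v\times X^m$ of codimension bounded in terms of $D,r'$. It is therefore determined over $O$, where $\Gamma$ is the virtual class of $\CQ$.

Pushing $\alpha'$ along $\CQ\to\BP$ means integrating over $M_{u'}$ a universal polynomial in $x'$ and $z$. We define $\nabla'\alpha'$ to be the result. It has the required form by Theorem \ref{nonpos}(c). This gives the left side of \eqref{symeq}, and symmetry gives the right side.

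Finally let $r=0$, and let $\alpha$ be the polarization of $M_u$. On the closed fiber, the number $\nabla\alpha$ is the degree of $\alpha$ on the general virtual fiber of $\BP$ over the moduli space of stable objects of class $w$. The symplectic form $\sigma$ of $M_u\times M_v$ is generically pulled back from that space. So $\nabla\alpha=0$ would imply $\int_{M_u\times M_v}c_1\alpha\,(\sigma\bar\sigma)^{n_w}=0$, contradicting the Fujiki relation.
\end{proof}

\section{Rigidity}\label{sec4}

A statement holds \emph{in low degrees} if, for each $D$, it holds in degrees at most $D$ once the Mukai vectors involved are long enough. Each argument below uses its hypotheses only in a range of degrees bounded in terms of $D$ and the defect.

\subsection{Hard Lefschetz}
We adjoin to $\st$ a vector $a$ with $(a,a)=1$. That is, we extend scalars to the algebra of functions on the unit sphere of $\st$. Since $\st$ has rank $22>0$, this algebra is the direct sum of the harmonic parts of the $\Sym^k\st$. So the extension is faithful, and a morphism descends if its derivatives along the sphere vanish. We put $e=(x_1,a)$.

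A linear statement about tensors built from the pairing, with at most $20$ factors, may be checked in cohomology. Indeed the Brauer algebra is semisimple and acts faithfully in this range.

\begin{lem}\label{HL}
In low degrees $p$, the pairing $\BE(fg\,e^{2n_w-2p})$ on $\CA_w^p$ is perfect.
\end{lem}

\begin{proof}
The Gram matrix lies in a finite dimensional algebra of Brauer diagrams. It suffices to show that, after a change of basis, it has an invertible limit as $n=n_w\to\infty$.

Division by $e^p$ identifies $\CA^p_w$ with the polynomials of weighted degree at most $p$ in the functions $x_k/e^k$. These are coordinates modulo twisting and the scaling $x_k\mapsto s^kx_k$. By Laplace's method, the weight $e^{2n}$ concentrates the Gaussian at $G_1=\pm\gamma$, where $\gamma=\sqrt{-2n}\,a$. The two points are exchanged by scaling. The fluctuations have the original covariance, except that the variance of $e$ is halved.

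After centering and rescaling, our coordinates converge to linear forms in the fluctuations. Those of weight at most $k$ span the forms in $G_1,\dots,G_k$ which kill the tangent vectors to twisting and scaling,
\[
(w,\ 2\gamma,\ 3w,\ 4\gamma,\dots),\qquad(\gamma,\ 4w,\ 6\gamma,\ 8w,\dots).
\]
For the inverse covariance these vectors are orthogonal. Their norms are asymptotically proportional to $1-2+\cdots\pm k$ and $-2+4(2-3+\cdots\pm k)$, which are nonzero. So the covariance is nondegenerate in each weight. Gram--Schmidt and Wick ordering preserve the weight filtration, and they show that the limit is perfect.
\end{proof}

The Lefschetz decomposition now defines, in low degrees, the dual Lefschetz operator $\Lambda$.

\subsection{Two injectivity results}
For the rest of this section let $u\perp v$, with $U=u^2$, $V=v^2$, and $w=u+v$. We write the classes on $M_u$ and $M_v$ as
\[
Au+\alpha v+x,\qquad\beta u+Bv+y.
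\]
Here $x,y$ now denote the $\st$-components, $A=1+A_2+\cdots$, $B=1+B_2+\cdots$, and $\alpha,\beta,x,y$ begin in degree $1$. The algebra $\CA_w$ is freely generated by $\Xi=\xi+\beta_1-\alpha_1$ and the components of
\[
\hat A=(A+\beta e^{-\xi})e^{-\beta_1},\qquad\hat B=(B+\alpha e^\xi)e^{-\alpha_1},\qquad\hat z=(xe^\xi+y)e^{-\alpha_1}.
\]
The \emph{order} of a monomial is its number of factors other than $\xi$. We have
\begin{equation}\label{chern}
\frac{c_{i+1}}{i!}=U\beta_{i+1}-(-1)^iV\alpha_{i+1}-(-1)^i\sum_{k+l=i+1}(-1)^l(x_k,y_l)+\cdots.
\end{equation}
The omitted terms have order at least $2$, and those without a factor $\alpha$ or $\beta$ have order at least $4$.

For $\gamma\in\CA^p_w$, let $\varphi\gamma$ and $\varphi_\eta\gamma$ be the coefficients of $\beta_1$ and $(y_1,\eta)$ in the part of $\Theta\gamma$ of bidegree $(p,1)$. Define $\varphi'$ and $\varphi'_\eta$ in the same way, with $u$ and $v$ exchanged.

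\begin{lem}\label{bij}
The map $\varphi:\CA_w^p\to\CA_u^p$ is an isomorphism, and so is $\varphi'$.
\end{lem}

\begin{proof}
Twist $z$ by $e^{-\xi}$. Then the formula for $\varphi$ makes sense on all polynomials, and commutes with twisting. It suffices to prove that this extension is bijective. Put $\zeta=-\xi$, $s_k=k!V\alpha_k$, and $r_k=k!UA_k$, now for all $k\geq1$. The extension acts only on these variables, and it equals $\pm\CT_\zeta((J-U)\mathcal Y)$, where
\[
\mathcal Y=\exp\Big(\sum\frac{s_k\zeta^{-k}}k\Big)\exp\Big(V\sum\zeta^k\partial_{s_k}\Big),\qquad J=\sum\big(kU\zeta^k\partial_{r_k}-r_k\zeta^{-k}\big).
\]
As $U,V>0$, there is a positive definite inner product with $s_k^\dagger=kV\partial_{s_k}$ and $r_k^\dagger=kU\partial_{r_k}$. For it, $\CT\mathcal Y$ is positive definite and $\CT(J\mathcal Y)$ is skew-adjoint.
\end{proof}

Call a monomial of $\CA_u\otimes\CA_v$ \emph{mixed} if both of its degrees are at least $2$. Let $\tau_p=(z^\vee,z)_p\in\CA_w^p$.

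\begin{lem}\label{mixed}
If $p\geq3$, $\gamma\in\CA_w^p$, and $\Theta\gamma$ has no mixed terms, then $\gamma=0$.
\end{lem}

\begin{proof}
Let $\gamma^{(m)}$ be the part of $\gamma$ with $m$ factors $\hat A,\hat B,\hat z$. Its image begins in order $m+1$. That term, the \emph{leading term}, is obtained by linearizing these factors and \eqref{chern}. Each of its monomials contains $\alpha$ or $\beta$.

\emph{Step 1.} Let $m\geq1$. Assume that the leading term has no mixed monomial with a factor $A,B,x$, or $y$. We claim that $\gamma^{(m)}=0$ if $m\geq2$, and that $\gamma^{(1)}$ is a combination of $\hat A_p$, $\hat B_p$, and $\Xi^{p-1}\hat z_1$.

Consider $\gamma^{(m)}(\xi,A,B,xe^\xi+y)$. A term $\xi^if$ with $f$ of bidegree $(k,l)$ produces $\beta_{i+1}f$ and $\alpha_{i+1}f$. So either $k,l\leq1$, or $i=0$ and $kl=0$. Setting $x=0$, we see that a term involving $\hat z$ is either $\Xi^{p-1}\hat z_1$ or a polynomial in $\hat B,\hat z$. In the latter case the part linear in $x$ excludes everything but $\hat z_p$, and $\hat z_p$ is excluded by its term $x_{p-1}\xi$. What remains is $f(\hat A)+g(\hat B)$. The leading term of $f(\hat A)$ contains $-V\alpha_{k-1}\beta_2\,\partial f/\partial A_k$. So $f=0$ if $m\geq2$, and likewise $g=0$.

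\emph{Step 2.} Monomials without $\alpha,\beta$ do not occur in leading terms. By \eqref{chern}, the mixed monomial $(x_2,y_{p-1})$ shows that $\gamma^{(0)}=0$. Then $x_1\cdot(x_1,y_{p-1})$ excludes $\Xi^{p-1}\hat z_1$. The coefficient of $\alpha_{p-1}\beta_2$ gives
\[
\gamma^{(1)}=\lambda\,(U\hat A_p+V\hat B_p).
\]
By Step 1 it remains to show that $\lambda=0$.

\emph{Step 3: $p$ odd.} Let $Q$ be the part of $\gamma^{(2)}$ which is quadratic in $\hat z$. The mixed monomials $\beta_lx_ix_k$ and $\alpha_ly_iy_k$ with $l\geq2$ show that $Q(\xi,xe^\xi)$ and $Q(\xi,y)$ do not depend on $\xi$. So $Q=\sum_{k+l=p}(-1)^l(\hat z_k,K\hat z_l)$, where $K$ may be taken skew because $p$ is odd. The coefficient of $\beta_1x_{p-1}y_1$ gives $2K=\lambda\cdot\mathrm{id}$. Hence $\lambda=0$.

\emph{Step 4: $p$ even.} The linear part of $\tau_p$ is $2(U\hat A_p+V\hat B_p)$. Up to terms which are not mixed, $\Theta\tau_p=-2F$ with $F=\mathsf p((\pi e^\xi)_p)$. This is a polynomial in the $\pi_k$. It is nonzero, as one sees by taking $\pi=e^s-1$. Its quadratic part $\sum_i(-1)^i\pi_{p-i}\pi_{i+1}$ vanishes.

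So the lowest part of $F$ has some order $m\geq3$ and degree $p+1\geq5$. It contains mixed monomials, and it involves only $\alpha$ and $\beta$. Apply Step 1 successively to $\gamma-\lambda\tau_p/2$. Its parts with at most $m-1$ factors vanish, so its image has no terms of order $m$. Thus $\lambda=0$.
\end{proof}

\subsection{Conserved operators}
A homogeneous triple $D=(D_u,D_v,D_w)$ of operators, defined in low degrees, is \emph{conserved} if
\[
\Theta D_w=(D_u\otimes1+1\otimes D_v)\Theta.
\]
For example, multiplication by $x_1(\eta),y_1(\eta),\hat z_1(\eta)$ is conserved for $\eta\in\st$. We denote it by $e_\eta$, so that $e=e_a$.

\begin{prop}\label{rigid}
Let $D$ be conserved.
\begin{enumerate}
\item[(a)] If $D_u$ and $D_v$ take no nonzero values in degrees at most $2$, then $D=0$.
\item[(b)] If $D$ has degree $1$, then $D=e_\eta$ for some $\eta\in\st$.
\item[(c)] If $D$ has degree $0$, and $D_u,D_v$ are self-adjoint and commute with $e$ and $\Lambda$, then $D_u,D_v,D_w$ are scalars.
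\end{enumerate}
\end{prop}

\begin{proof}
(a) We have $\varphi D_w=D_u\varphi$ and $\varphi'D_w=D_v\varphi'$. By Lemma \ref{bij}, the three operators have the same least degree $p\geq3$ of a nonzero value. If $D_w\gamma$ has degree $p$, then $\Theta D_w\gamma=(D_u+D_v)\Theta\gamma$ has no mixed terms. This contradicts Lemma \ref{mixed}.

For (b) and (c) we record some formulas. We have $\Theta1=c_1=U\beta_1-V\alpha_1$ and $\Theta\hat z_1=c_1(x_1+y_1)$. The parts of $\Theta\Xi$ of bidegrees $(1,1)$ and $(2,0)$ are
\[
\Omega=-(x_1,y_1)-(UV+U+V)\alpha_1\beta_1,\qquad\Pi=V\big(\alpha_2+(\tfrac V2+1)\alpha_1^2\big).
\]
On $\CA_w^2$ the map $\varphi_\eta$ is given by
\begin{align*}
\hat z_1(\eta')^2&\mapsto-2V(\eta,\eta')\alpha_1x_1(\eta'),&\Xi^2&\mapsto2x_2(\eta)+(V+2)\alpha_1x_1(\eta),\\
\Xi\hat z_1(\eta')&\mapsto(\eta,\eta')\Pi-x_1(\eta)x_1(\eta'),&\hat B_2&\mapsto-\alpha_1x_1(\eta),\\
\hat z_2(\eta')&\mapsto V(\eta,\eta')\alpha_1^2-x_1(\eta)x_1(\eta'),&\hat A_2&\mapsto0.
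\end{align*}
So $A_2$ does not occur in the image of $\varphi_\eta$. The common kernel of all $\varphi_\eta,\varphi'_\eta$ is spanned by $\tau_2=2U\hat A_2+2V\hat B_2-(\hat z_1,\hat z_1)$. Moreover
\begin{gather*}
\varphi\hat A_2=UA_2-V\alpha_2-\tfrac{V^2}2\alpha_1^2,\qquad\varphi\hat B_2=U\big(\alpha_2-(V+\tfrac12)\alpha_1^2\big),\\
\varphi\tau_2=U\big(2UA_2-(x_1,x_1)-(3V^2+V)\alpha_1^2\big)=-U\big(c_2(M_u)+3V^2\alpha_1^2\big).
\end{gather*}

(b) Apply conservation to $1$. After subtracting some $e_\eta$, we find
\[
D_w1=0,\qquad D_u1=\mu U\alpha_1,\qquad D_v1=\mu V\beta_1,\qquad D_u\alpha_1=D_v\beta_1=0
\]
for some $\mu$. Next apply it to $\hat z_1(\eta)$, in bidegrees $(2,1)$ and $(1,2)$. We get $D_w\hat z_1(\eta)=\lambda_\eta\tau_2$ and
\[
UD_ux_1(\eta)=\lambda_\eta\varphi\tau_2+\mu V^2\alpha_1x_1(\eta).
\]
For $\Xi$ we get $\varphi_\eta D_w\Xi=-D_ux_1(\eta)$ and $\varphi D_w\Xi=\mu V\Pi$. The coefficient of $A_2$ in the first equation gives $\lambda_\eta=0$. That equation and its analogue for $v$ then give
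\[
D_w\Xi=\mu\big(\tfrac{V^2}U\hat B_2-\tfrac{U^2}V\hat A_2\big)+\lambda\tau_2.
\]
The coefficients of $(x_1,x_1)$ and $A_2$ in the second equation give $\lambda=\mu=0$. Now (a) applies.

(c) Subtract scalars so that $D_u1=D_v1=0$. By (b) we have $[D,e_\eta]=e_{K\eta}$, where $K$ is symmetric and $Ka=0$. Conservation on $1$ gives $D_u\alpha_1=\mu\alpha_1$ and $D_v\beta_1=\mu\beta_1$. Conservation on $\Xi$ shows that $(D_u+D_v)\Omega$ is a multiple of $\Omega$, so $K=\mu\cdot\mathrm{id}$. Hence $K=\mu=0$. Thus $D$ vanishes in degrees at most $1$ and commutes with all $e_\eta$. Also $D_u\Pi=0$, and $\varphi_\eta D_w=D_u\varphi_\eta$.

In degree $2$ the image of $D_u$ is primitive. The class $\varphi\tau_2$ is not, as its product with $e^{2n_u-2}$ has negative degree. Therefore $D_w\gamma=0$ as soon as $D_u\varphi_\eta\gamma$ and $D_v\varphi'_\eta\gamma$ vanish for all $\eta$.

This applies first to $\hat A_2$ and $\hat B_2$. So $D_u$ kills $\varphi\hat B_2$ and $\Pi$, and hence $\alpha_1^2$; the same holds for $v$. It then applies to every monomial other than $\Xi^2$. In particular $D_w\hat z_2=0$, so $D_ux_2=D_vy_2=0$. Finally it applies to $\Xi^2$. We conclude by Lemma \ref{bij} and (a).
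\end{proof}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB}}\label{sec5}

In this section $x,y$ again denote the full $\sH$-valued classes.

\subsection{Long Mukai vectors}
Let $u\perp v$ and $w=u+v$. We apply Proposition \ref{sym} with two equal decompositions, and define $\rho_w(\gamma)=T(\gamma,\alpha_0)$. Then
\begin{equation}\label{adj}
T(\gamma,\alpha)=\rho_w(\gamma\cdot\nabla\alpha).
\end{equation}
The functional $\rho_w$ has no negative defect. It also satisfies hard Lefschetz in low degrees. Indeed $\Theta$ is split injective by Lemma \ref{bij}, and $\CA_u\otimes\CA_v$ satisfies hard Lefschetz. So by \eqref{adj} the symmetric Lefschetz pairing on $\CA_w^p$ has a left inverse.

\begin{prop}\label{heavy}
Fix $D$ and $J$. If $u\perp v$ are long enough, there is a gauge in which $\rho_u,\rho_v,\rho_w$ vanish in defects $1,\dots,J$ on $\BQ[e]\cdot\CA^{\leq D}$.
\end{prop}

\begin{proof}
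Assume that the defects $1,\dots,j-1$ vanish in a much larger range of degrees. We remove the defect $j$.

\emph{Step 1: a canonical splitting.} For each of $u,v,w$, let $\mathbf M$ be the free $\BQ[e]$-module on the primitive parts $\mathbf P^p\subset\CA^p$ of low degree. Write $\mathbf M=\mathbf L\oplus\mathbf N$, where $\mathbf L$ is spanned by the $e^k\mathbf P^p$ with $k\leq2n-2p$, and $\mathbf N$ by the others. Here $n$ is $n_u$, $n_v$, or $n_w$. For $m\in\mathbf L$, write $em=\bar em+\mathbf n(m)$ accordingly. The operators $\bar e,\Lambda$ make $\mathbf L$ a finite $\mathfrak{sl}_2$-module.

Expand $\mathbf B(m,m')=\rho(mm')$ by defect as $\mathbf B_0+\mathbf B_j+\cdots$. The form $\mathbf B_0$ has radical $\mathbf N$. Define an operator $\varepsilon$ on $\mathbf L$, of degree $1-j$, by
\[
\mathbf B_0(\varepsilon m,m')=\mathbf B_j(\mathbf n(m),m').
\]
It raises the degree of the primitive generator by at most $j-1$, so it is defined in our range. By $\mathfrak{sl}_2$-theory there is a unique decomposition
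\[
\varepsilon=\theta+[\bar e,\sX],\qquad[\Lambda,\theta]=0,\qquad\deg\sX=-j.
\]

Let $F=F_0+F_j+\cdots$ be a multilinear form on the modules $\mathbf M$ which is killed by a signed sum of the operators $e$. Assume that in each argument
\begin{equation}\label{admissible}
F_0(\mathbf N)=0,\qquad F_j(\mathbf n(m))=F_0(\varepsilon m).
\end{equation}
Let $\bar e,\theta$ act on all arguments with these signs, and let $\sX$ act without signs. Then on $\mathbf L$
\begin{equation}\label{key}
(F_j-F_0\sX)\,\bar e=-F_0\theta.
\end{equation}
If $F_0$ has weight zero, it is $\mathfrak{sl}_2$-invariant. The right side of \eqref{key} is then killed by $\Lambda$ and lies in the image of $\bar e$, so it vanishes. Since $\bar e$ is injective in negative weights, $F_j=F_0\sX$.

This applies to $\mathbf B$. It also applies to $T$, where \eqref{admissible} for the argument $\gamma$ is supplied by \eqref{adj}. Comparing the two conclusions, we find that \emph{$\sX$ is conserved}. So is $\Lambda$, by the invariance of $T_0$.

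For $F=\mathbf B(x_km,m')$, write $F_j-F_0\sX=\mathbf B_0(\delta_km,m')$. The operator $\delta_k$ on $\mathbf L$ is self-adjoint of degree $k-j$, and it equals $[\sX,x_k]$ in low degrees. Also $\delta_1(a)=\theta$.

\emph{Step 2: $\delta_1(\eta)$ is a scalar for $\eta\in\st$.} This operator is conserved. By \eqref{key}, its components under $\mathfrak{sl}_2$ have spin at most $j$. They are therefore determined by their values in low degrees, and they are conserved. A component of spin $s\geq1$ generates a nonzero conserved operator of degree $1$. By Proposition \ref{rigid}(b) this is some $e_{\eta'}$, so $s=1$.

For $j\geq3$ we get $\delta_1(\eta)=0$. For $j=1$, the spin $1$ component is of the form $[\Lambda,e_{\eta'}]$, which is skew-adjoint and so must vanish. The spin $0$ component is a scalar by Proposition \ref{rigid}(c).

For $j=2$, we compare with the Looijenga--Lunts--Verbitsky (LLV) algebra \cite{LL}, in degrees at most $4$. There $\delta_1(\eta)$ is the lowering operator attached to a vector $K\eta\in\st$. As the $e_\eta$ commute, $[\delta_1(\eta),e_{\eta'}]$ is symmetric in $\eta,\eta'$. This gives $K\eta\wedge\eta'=K\eta'\wedge\eta$, and so $K=0$.

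In particular $\theta$ is a scalar, which is zero for $j\geq2$. Extend $\sX$ from low degrees to $\mathbf M$ by $\sX(e^kf)=e^k\sX f+k\theta e^{k-1}f$. By the definition of $\varepsilon$,
\begin{equation}\label{cobound}
\mathbf B_j(m,m')=\mathbf B_0(\sX m,m')+\mathbf B_0(m,\sX m')\qquad\text{on all of }\mathbf M.
\end{equation}

\emph{Step 3: $\sX$ does not depend on $a$.} For $u$ and $v$, differentiate \eqref{cobound} along the sphere, with $m=e^kf$ and $m'=g$. By Step 2, the terms coming from the derivative of $e$ cancel, being \eqref{cobound} for $e^{k-1}e_\eta f$. So the derivative $\dot\sX$ satisfies
\[
\mathbf B_0(\dot\sX(e^kf),g)+\mathbf B_0(e^kf,\dot\sX g)=0.
\]
Taking $f=g=1$ shows that $\dot\sX$ commutes with $e$. Taking $f\in\mathbf P^p$ and $g\in\CA^{p-j}$ gives $\dot\sX f=0$. Thus $\sX_u$ and $\sX_v$ descend, and so does $\sX_w$. From now on \eqref{scalars} applies.

\emph{Step 4: the other generators.} By \eqref{key}, each $\delta_k$ commutes with $\bar e$. Hence $\delta_k=0$ for $k<j$, and $\delta_j$ commutes with $\Lambda$.

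Let $j=2$. On $\BP$, the difference $z_2-x_2-y_2$ of normalized classes is a polynomial in $\Xi$ and the degree $1$ classes. All of these commute with $\sX$. So $\delta_2$ is conserved, and it is a scalar by Proposition \ref{rigid}(c).

Let $j=1$, and consider $\delta_1$ in the remaining direction $\alpha_1$, $\beta_1$, or $\Xi$. It commutes with $\Lambda$ and all $e_\eta$. In degrees at most $2$ it therefore commutes with the rotations $\mathfrak{so}(\st)$ of the LLV algebra. (For $w$, restrict these rotations along $\Theta$.) So in these degrees it is a combination of Brauer diagrams with coefficients in $\Hom^1(\one,\one)=0$.

In every case, $\sX_u$ and $\sX_v$ act as derivations in degrees at most $j+2$. Moreover $\sX$ kills $\alpha_1$, $\beta_1$, and $\Xi^k$ for $k\leq j+2$.

\emph{Step 5: $\sX$ is a gauge transformation.} Define $K_u\in\Hom^j(\sH,\sH)$ by $K_uu=\sX x_j$ and $K_ux_1=\sX x_{j+1}$. Define $K_v$ similarly. Conservation on the $\Xi^k$ shows that $\sX$ kills the $c_i$, and hence $(y^\vee,x)$, as far as values of bidegree at most $(2,1)$ or $(1,2)$ are concerned. This means
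\[
K_u+(-1)^jK_v^*=0,\qquad\sX x_{j+2}=K_ux_2,\qquad\sX y_{j+2}=K_vy_2.
\]
Now apply conservation to $(ze^s)_{j+1}$, where $s$ is chosen so that $(ze^s)_1\perp w$. The map $\mathsf p$ is injective in degree $1$. Hence
\[
K_u\big(x_1+(\xi+s)u\big)+K_v(y_1+sv)
\]
is a function of the sum of the two arguments. The arguments range over all pairs with sum in $w^\perp$. Therefore $K_u=K_v=:K$.

The derivation $x\mapsto Kx$ is conserved, since it is additive and kills $(y^\vee,x)$. It equals $\sX$ by Proposition \ref{rigid}(a). By \eqref{cobound}, the gauge transformation $\exp(-K)$ removes the defect $j$, and it does not change the smaller defects.
\end{proof}

\subsection{Return to $X$}\label{descent}

\begin{prop}\label{light}
For any $J$, and a suitable $\CW$, there is a gauge in which $\rho_{v_0}$ vanishes in defects $1,\dots,J$.
\end{prop}

\begin{proof}
Write $u=v_0$.

\emph{Step 1: choice of vectors.} We want primitive vectors with
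\[
w=u+v=u'+v',\qquad u'\perp v',
\]
where $r=(u,v)$ is large but fixed, and $v,u',v'$ are arbitrarily long. Let $\iota$ be a primitive endomorphism of $N$ with $\iota g\perp g$ for all $g$; it has trace zero. Put $v'=\iota u'$ and $v=(1+\iota)u'-u$.

Modulo a prime $p$, at most $p+1$ of the $p^2$ classes $u'$ make $v'$ or $v$ vanish. For almost all $p$, at most two do. By the usual sieve, $v$ and $v'$ are primitive for a set of $u'$ of positive density in any open cone. Fix one with $r$ large. Then move $u'$ along the line on which $r$ is constant, by sufficiently divisible steps. This preserves primitivity.

Let $v^*$ be a primitive vector orthogonal to $v$; it is long as well. We take $\CW=\{u,v,v^*,u',v'\}$. All widths are large.

\emph{Step 2: an invariant form.} We compute modulo defects greater than $J$. Use the gauge which Proposition \ref{heavy} provides for $(u',v')$, so that $\rho_w$ has pure defect $0$. The same proposition for $(v,v^*)$ gives $y=g\tilde y$, for some gauge transformation $g$, where the integrals of $\tilde y$ have pure defect $0$. Put $\tilde e=(\tilde y_1,a)$ and
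\[
F(\gamma,k)=\int_{M_v}\Theta(\gamma)\tilde e^k\in h(X),\qquad Q=\int_XF(\gamma,k)F(\gamma',k'),\qquad\gamma,\gamma'\in\mathbf M_w.
\]
The difference $F(e\gamma,k)-F(\gamma,k+1)$ is $F(\gamma,k)$ times $(x_1,a)+\text{const}$. So $Q$ is killed by a signed sum of the four Lefschetz operators.

The form $Q$ vanishes for $k>2n_v$. It also vanishes for $\gamma\in\mathbf N_w$. Indeed, defect at most $J$ then forces $\alpha=\tilde e^kF(\gamma',k')$ to have low degree, and \eqref{symeq} gives $Q=\rho_w(\gamma\nabla\alpha)=0$.

Thus $Q$ is a functional on a tensor product of four finite $\mathfrak{sl}_2$-modules, and it kills the image of the raising operator. Its defect $j$ part is supported in weight $2j$, which lies in that image for $j>0$. Hence $Q$ has pure defect $0$.

We now take $k=k'=2n_v$. Up to a nonzero constant, $F(\gamma)=\Theta(\gamma)|_{y=gv}$ for $\gamma$ of low degree.

\emph{Step 3: $gv=v$.} Decompose $x=x^uu+x^vv+x^\st$, and twist so that $x_1^u=0$. Normalizing $z$ by its $u$-component gives generators of $\CA_w$. At $y=gv$ they become the components of $x+ye^{-\xi}$. One of them is $-\Xi$, where $\Xi=\xi-x_1^v$.

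Suppose that $gv-v$ has a leading term $b$ of degree $j\leq J$. It lies in $\st$ by \eqref{scalars}. For $\gamma=\Xi^{r-2}(x+ye^{-\xi})^\st_{j+1}$ we have $F(\gamma)=-b$. For $\gamma'$ with $F(\gamma')=h^{2n}$, the form $Q$ then has a nonzero term of defect $j$. This is a contradiction. (Such a $\gamma'$ is constructed in Step 4, using only directions in $N$.)

\emph{Step 4: conclusion.} At $y=v$, every monomial in $x$ is the leading coefficient in $\xi$ of an element $\gamma_0\in\CA_w$, whose degree does not depend on $r$. This is clear for $x^u_l$ and $x_l^\st$. For $x^v_l$, use the components $g_k$ of
\[
e^\Xi(x^v+e^{-\xi})=e^\Xi x^v+e^{-x_1^v}.
\]
The matrix $(1/(k-i)!)$, with $l<k\leq2l$ and $1\leq i\leq l$, is invertible. So some combination of the $\Xi^{2l-k}g_k$ has leading term $x_l^v\xi^l$.

Multiplying $\gamma_0$ by a power of $\Xi$, we obtain $\gamma$ of degree $r-1$ in $\xi$, and $F(\gamma)$ is the given monomial. For $r$ large this covers all degrees up to $2n+J$. Take $\gamma'=\Xi^{r-1}$ and apply Step 2.
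\end{proof}

\subsection{The main theorems}\label{final}
Theorems \ref{thmA} and \ref{thmB} follow from an explicit presentation.

\begin{thm}\label{thmC}
Let $X$ be any projective variety of $K3^{[n]}$-type, with $n\geq2$. There are a motive $\sH=\BQ v_0\oplus\sV_X$ with a perfect symmetric pairing, and classes $x_k$, such that
\[
[\Delta_X]=c_{2n}\big((y^\vee,x)\big),\qquad\ch(T_X)=2+(x^\vee,x),
\]
and for $f\in\CA_{v_0}^d$,
\[
\int_Xf(x)=\begin{cases}(-1)^n\,\BE f&d=2n,\\0&d\neq2n.\end{cases}
\]
\end{thm}

\begin{proof}
First let $X=M_{v_0}$, and apply Proposition \ref{light} with $J=6n$. By \eqref{diag}, a class on $X$ is determined by its integrals against monomials of degree at most $2n$. So all monomials of degree in $(2n,6n]$ vanish. For dimension reasons $x_k=0$ for $k>4n$. Hence every monomial of degree greater than $2n$ vanishes. Together with Theorem \ref{nonpos}, this proves the statement.

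The statement is a collection of identities between correspondences, so it is preserved by specialization. By Proposition \ref{family}(b), every polarized variety of the given type is a specialization of $M_{v_0}$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thmA} and \ref{thmB}]
Let $\mathfrak p_{2k}$ be the part of $c_{2n}((y^\vee,x))$ of degree $2n-k$ in $y$ and $k$ in $x$. It factors through $\CA^k_{v_0}$. By Theorem \ref{thmC} it kills the monomials of degree different from $k$, and so it fixes those of degree $k$. Hence the $\mathfrak p_{2k}$ are orthogonal projectors with sum $[\Delta_X]$, and $h_{2k}(X)=(X,\mathfrak p_{2k})$ is the image of $\CA^k_{v_0}$. This decomposition is multiplicative, and $c_k(X)$ is a polynomial of degree $k$.

By the Fujiki relation, $x_1$ identifies $\sV_X$ with $h_2(X)(1)$. The surjection $\CA_{v_0}\to h(X)$ is split, and its kernel is the radical of the Gaussian pairing. The algebra and the pairing depend only on $n$ and the quadratic motive $\sV_X$. This proves Theorem \ref{thmB}.
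\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
(a) By \cite{B} it suffices to show that $\lambda^{n+1}=0$ for isotropic $\lambda\in\CH^1(X)_\BC$. An element of $\CA_{v_0}^{n-1}$ has at most $n-1$ Gaussian factors. So it pairs to zero with $\lambda^{n+1}$, by Wick's rule.

(b) Decompose $\Sym\sV_X$ into harmonic parts, and let $q\in\Sym^2\sV_X$ be the inverse of the pairing. By Theorem \ref{thmC}, the cohomological relations are stable under the orthogonal group of $H^2(X,\BC)$. It therefore suffices to treat a relation $\lambda^kP(q,c_i)$ which holds for all isotropic $\lambda$, viewed as a morphism from the harmonic part of $\Sym^k\sV_X$.

Let $d$ be the dimension of this cycle. Its pairings with $\CA_{v_0}^d$ are encoded by a polynomial in the inner products of $\lambda$ and of vectors $J_1,J_2,\ldots\in\sV_X$ dual to $x_1,x_2,\ldots$. This polynomial has weight at most $d$, where $J_i$ has weight $i$. It vanishes on $H^2(X,\BC)=\BC^{23}$. By the second fundamental theorem of invariant theory, it lies in the ideal of $24\times24$ minors. Such a minor has weight at least $2(1+\cdots+23)=552$. So the polynomial is zero for $d\leq551$.

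(c) The class $o_X$ splits off $h_0(X)$. So $\Gamma^m(X,o_X)$ is the integral of the $m$-fold product on $\bigoplus_{k>0}h_{2k}(X)$. This product vanishes for $m>2n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
By \cite[Proposition 2.1]{MSY} there is a Hodge isometry $H^2(X,\BQ)\simeq H^2(X',\BQ)$. It is algebraic by \cite{Mark3}, so it lifts to a morphism $f:\sV_X\to\sV_{X'}$. By assumption $f^*f$ and $ff^*$ are unipotent. Then $f(f^*f)^{-1/2}$ is an isometry, and Theorem \ref{thmB} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Abuaf} R. Abuaf, \emph{Derived invariance of holomorphic two-forms and homological motives of stably holomorphically symplectic varieties}, arXiv:2611.11708.
\bibitem{Add} N. Addington, \emph{New derived symmetries of some hyperk\"ahler varieties}, Algebr. Geom. 3 (2016).
\bibitem{BM} A. Bayer and E. Macr\`i, \emph{Projectivity and birational geometry of Bridgeland moduli spaces}, J. Amer. Math. Soc. 27 (2014).
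\bibitem{B} A. Beauville, \emph{On the splitting of the Bloch--Beilinson filtration}, in Algebraic cycles and motives, Vol. 2, Cambridge Univ. Press, 2007.
\bibitem{BV} A. Beauville and C. Voisin, \emph{On the Chow ring of a $K3$ surface}, J. Algebraic Geom. 13 (2004).
\bibitem{Br} T. Bridgeland, \emph{Stability conditions on $K3$ surfaces}, Duke Math. J. 141 (2008).
\bibitem{CR} J. Chuang and R. Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008).
\bibitem{Del} P. Deligne, \emph{D\'ecompositions dans la cat\'egorie d\'eriv\'ee}, in Motives, Proc. Sympos. Pure Math. 55, 1994.
\bibitem{FLV} L. Fu, R. Laterveer, and C. Vial, \emph{The generalized Franchetta conjecture for some hyper-K\"ahler varieties}, J. Math. Pures Appl. 130 (2019).
\bibitem{FTV} L. Fu, Z. Tian, and C. Vial, \emph{Motivic hyper-K\"ahler resolution conjecture, I: generalized Kummer varieties}, Geom. Topol. 23 (2019).
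\bibitem{FV} L. Fu and C. Vial, \emph{A motivic global Torelli theorem for isogenous $K3$ surfaces}, Adv. Math. 383 (2021).
\bibitem{GJT} J. Gross, D. Joyce, and Y. Tanaka, \emph{Universal structures in $\BC$-linear enumerative invariant theories}, SIGMA 18 (2022).
\bibitem{IO} V. Ivanov and G. Olshanski, \emph{Kerov's central limit theorem for the Plancherel measure on Young diagrams}, in Symmetric functions 2001, Kluwer, 2002.
\bibitem{LL} E. Looijenga and V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).
\bibitem{LV} W. Lowen and M. Van den Bergh, \emph{Hochschild cohomology of abelian categories and ringed spaces}, Adv. Math. 198 (2005).
\bibitem{MZ} A. Marian and X. Zhao, \emph{On the group of zero-cycles of holomorphic symplectic varieties}, \'Epijournal G\'eom. Alg\'ebrique 4 (2020).
\bibitem{Mark1} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).
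\bibitem{Mark2} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011.
\bibitem{Mark3} E. Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$ type are algebraic}, Compos. Math. 160 (2024).
\bibitem{MM} E. Markman and S. Mehrotra, \emph{Integral transforms and deformations of $K3$ surfaces}, arXiv:1507.03108.
\bibitem{MN} D. Maulik and A. Negu\c t, \emph{Lehn's formula in Chow and conjectures of Beauville and Voisin}, J. Inst. Math. Jussieu 21 (2022).
\bibitem{MSY} D. Maulik, J. Shen, and Q. Yin, \emph{On the Orlov conjecture for hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.
\bibitem{NOY} A. Negu\c t, G. Oberdieck, and Q. Yin, \emph{Motivic decompositions for the Hilbert scheme of points of a $K3$ surface}, J. Reine Angew. Math. 778 (2021).
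\bibitem{OG} K. O'Grady, \emph{Computations with modified diagonals}, Rend. Lincei Mat. Appl. 25 (2014).
\bibitem{Perry} A. Perry, \emph{The semiregularity theorem for equivariant noncommutative varieties}, arXiv:2604.00511.
\bibitem{Pr} J. P. Pridham, \emph{Semiregularity as a consequence of Goodwillie's theorem}, arXiv:1208.3111.
\bibitem{SYZ} J. Shen, Q. Yin, and X. Zhao, \emph{Derived categories of $K3$ surfaces, O'Grady's filtration, and zero-cycles on holomorphic symplectic varieties}, Compos. Math. 156 (2020).
\bibitem{SV} M. Shen and C. Vial, \emph{The Fourier transform for certain hyperK\"ahler fourfolds}, Mem. Amer. Math. Soc. 240 (2016).
\bibitem{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, arXiv:math/0509076.
\bibitem{Vial} C. Vial, \emph{On the motive of some hyperK\"ahler varieties}, J. Reine Angew. Math. 725 (2017).
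\bibitem{Voisin} C. Voisin, \emph{On the Chow ring of certain algebraic hyper-K\"ahler manifolds}, Pure Appl. Math. Q. 4 (2008).
\end{thebibliography}
\end{document}
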